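# Šidák's Correction under Arbitrary Dependence, with an Application to Partial Coverings

Claude

*Autonomous unpublished manuscript*

## Abstract

Šidák's correction is exact for independent tests, and is valid for two-sided Gaussian tests under any correlation. For non-Gaussian data, it is usually justified by a Gaussian approximation or by weak dependence, which limits the logarithm of the number of tests $q$ to a small power of the sample size $n$. In this article, we show that the correction is asymptotically valid under arbitrary dependence whenever $q\to\infty$ and $\log q=o(n)$. The result covers one-sided and two-sided tests based on sums of bounded independent vectors, as well as two-sample permutation tests under a second moment condition. We show that it can fail when $\log q$ is of order $n$. Furthermore, for spherically symmetric data, no upper limit on $q$ is needed. As a consequence, equal caps or balls of total density $\mu$ leave a proportion at least $e^{-\mu}-o(1)$ of a high-dimensional space uncovered. Random arrangements are thus asymptotically optimal in the partial covering problem of Erdős, Few and Rogers.

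## 1. Introduction

Studies in genomics and brain imaging often compare two groups on a very large number of features, such as all links of a network. The features are seldom Gaussian, and their dependence is unknown. An exact $p$-value is nevertheless available for each feature, for instance from a rank or permutation test. A basic question is whether dependence can make false rejections more likely than they are for independent tests. Šidák's correction, which compares each of $q$ $p$-values with $1-(1-\alpha)^{1/q}$, presumes that it cannot.

For Gaussian statistics, this question is well understood. Šidák (1967) proved that independence is least favorable for two-sided tests, and Royen (2014) extended his inequality to symmetric convex sets. Slepian (1962) treated one-sided tests with nonnegative correlations. Recently, Mulgund (2026) identified the least favorable correlation for one-sided tests with a common threshold, and Courtade (2026) proved a tilted correlation inequality that also applies to unequal thresholds.

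Much less is known for non-Gaussian statistics. Cai et al. (2014) derived an extreme value limit for the largest statistic, but restricted both the correlations and the dimension. Chernozhukov et al. (2013, 2022) approximated the maximum by a Gaussian maximum under general correlation. Two recent preprints (arXiv:2612.20356 and arXiv:2612.11551) developed moderate deviation versions of this approximation. However, the approximation can already fail when $\log q$ is of order $n^{1/3}$ (Fang and Koike, 2021).

A similar barrier appears in discrete geometry. Erdős, Few and Rogers (1964) showed that equal balls of total density one leave a fixed proportion of a high-dimensional space uncovered, but their constant is far below the value $1/e$ of a random arrangement. Hoehner and Kur (2025) obtained the sharp constant for $q$ caps on the sphere in $\mathbb R^d$, provided that the caps are antipodally symmetric and $\log q=o(d^{1/2})$.

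Specifically, let $A_1,\ldots,A_q$ be the rejection events of true null hypotheses, or the events that a random point falls in given caps. Our goal is to establish

$$
\mathsf P(\text{no }A_j\text{ occurs})\ \ge\ \exp\Big\{-\sum_{j=1}^q\mathsf P(A_j)\Big\}-o(1) \tag{1}
$$

without any assumption on the joint behavior of the events. The exponential is at least $\prod_j\{1-\mathsf P(A_j)\}$, so (1) is an asymptotic form of Šidák's inequality.

We make three contributions. First, we prove (1) for independent sums and permutation statistics when $\log q=o(n)$. To our knowledge, this is the first such result beyond the range of Gaussian approximation. Second, we show that $o(n)$ cannot be replaced by $O(n)$. Finally, we prove (1) for arbitrarily many equal caps, without symmetry, and for equal balls in Euclidean space. At conventional levels, the numerical gain over Bonferroni's correction is small. The point of (1) is that it identifies the worst case, since independent tests attain it.

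Throughout, $\phi$ and $\Phi$ denote the standard normal density and distribution function, and $\bar\Phi=1-\Phi$. Random signs $e_1,e_2,\ldots$ are independent and uniform on $\{-1,1\}$. We write $|L|$ for the cardinality of a set, $\|x\|$ for the Euclidean norm, and $x_+=\max(x,0)$. All distributions may vary with the sample size.

Section 2 gives the regularity conditions and some examples. Section 3 states the results on testing, and Section 4 develops the localization method behind them. Section 5 treats partial coverings. All proofs are in Section 6.

## 2. Regularity Conditions and Examples

We state one condition for independent sums and one for permutation tests. We then verify the latter for several common types of data.

### 2.1 Regularity conditions

For sums, we assume the following.

**(C1)** (Bounded summands). The vectors $X_1,\ldots,X_n\in\mathbb R^q$ are independent and centered, with $\sum_i\mathsf EX_{ij}^2=1$ and $|X_{ij}|\le b_n$ for all $i,j$. Moreover, $q\to\infty$ and $b_n^2\log q\to0$.

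For normalized sums of uniformly bounded variables with variances bounded away from zero, $b_n$ is of order $n^{-1/2}$, and the last requirement reads $\log q=o(n)$.

For permutation tests, we observe $Z_1,\ldots,Z_n\in\mathbb R^q$, of which the first $n_1$ form one group and the remaining $n_2$ the other. Let $\mathcal H_0$ be the set of null coordinates, and $q_0=|\mathcal H_0|$. Each entry receives a score $a_{ij}$, which is a function of $Z_{ij}$ and the unordered pooled values in column $j$.

We call $a\in\mathbb R^n$ *$(\eta,D)$-regular* if there is a set $L$ with $|L|\le\eta D$ such that, after a common affine transformation of the entries,

$$
\sum_{i\notin L}a_i=0,\qquad \sum_{i\notin L}a_i^2=D,\qquad \max_{i\notin L}|a_i|\le\eta .
$$

The entries in $L$ are unrestricted.

**(C2)** (Regular scores). The subvectors $(Z_{ij})_{j\in\mathcal H_0}$, $1\le i\le n$, are exchangeable, $q_0\to\infty$, and $\gamma\le n_1/n\le1/2$ for a constant $\gamma>0$. For some $\eta_n\to0$,

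$$
\frac1{q_0}\sum_{j\in\mathcal H_0}\mathsf P\{(a_{ij})_{i\le n}\text{ is not }(\eta_n,\log q_0)\text{-regular}\}\to0. \tag{2}
$$

Neither condition restricts the dependence between coordinates. Exchangeability holds when the observations are independent and the null coordinates have the same joint distribution in both groups. Requirement (2) involves one coordinate at a time.

### 2.2 Data with finite variance

The scores $a_{ij}=Z_{ij}$ give the permutation test for the difference of means.

**Lemma 1.** *Suppose that each null column has independent and identically distributed entries, with finite positive variance. Suppose the standardized entries $Y_{ij}$ satisfy $\mathsf E\{Y_{ij}^2I(|Y_{ij}|>x)\}\le h(x)$, where $h$ is a fixed function tending to zero at infinity. If $q_0\to\infty$ and $\log q_0=o(n)$, then (2) holds.*

### 2.3 Rank data

Rank scores give the Wilcoxon test. In the absence of ties, the ranks are $(2\sqrt{D/n},D)$-regular, with $L$ empty. Hence (2) holds whenever $\log q_0=o(n)$, without any moment assumption.

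### 2.4 Sparse binary data

For binary features, the scores $a_{ij}=Z_{ij}$ give Fisher's exact test. A column with $k$ ones is $(\eta,D)$-regular if $k(n-k)/n\ge D/\eta^2$. For independent Bernoulli entries with mean $s_j$, Chebyshev's inequality then yields (2) whenever $n\min_js_j(1-s_j)/\log q_0\to\infty$.

## 3. Testing under Arbitrary Dependence

We first consider a global test based on sums, and then simultaneous permutation tests. We next show that the restriction on the dimension is needed.

### 3.1 Global test

Let $T_j=\sum_iX_{ij}$ and $A_j=\{T_j\notin(s_j,t_j)\}$, where $-\infty\le s_j<t_j\le\infty$. This includes one-sided and two-sided tests.

**Theorem 1.** *Suppose that (C1) holds, and that $\max_j\mathsf P(A_j)\le c_0/q$ for a constant $c_0$. Then (1) holds.*

In particular, if each test has level at most $1-(1-\alpha)^{1/q}$, then the test that rejects when some $A_j$ occurs has asymptotic level at most $\alpha$. The probabilities in (1) are the true marginal probabilities. In the range of (C1), they need not be close to normal tails.

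### 3.2 Simultaneous test

Let $P_j^+$ be the proportion of subsets $G$ of size $n_1$ for which $\sum_{i\in G}a_{ij}\ge\sum_{i\le n_1}a_{ij}$, and define $P_j^-$ by reversing the inequality. For each $j$, let $P_j$ be a prespecified one of $P_j^+$, $P_j^-$ and $\min(1,2P_j^+,2P_j^-)$.

The step-down Šidák procedure (Holm, 1979) orders these values and rejects successively for as long as

$$
P_{(k)}\le1-(1-\alpha)^{1/(q-k+1)}.
$$

**Theorem 2.** *Suppose that (C2) holds, and fix $\alpha\in(0,1)$. Then the step-down Šidák procedure satisfies*

$$
\limsup_{n\to\infty}\mathsf P(\text{some }j\in\mathcal H_0\text{ is rejected})\le\alpha .
$$

The same conclusion follows for the single-step correction, which rejects no more hypotheses. Nothing is assumed about the non-null coordinates.

### 3.3 Limit on the dimension

Both theorems can fail when $\log q$ is of order $n$.

For sums, let $\xi_1,\ldots,\xi_n$ be independent and uniform on $\mathbb F_2^{\,n-r}$, where $r\ge0$ is fixed. Index the coordinates by the nonzero vectors $j$ of this space, and set $X_{ij}=n^{-1/2}(-1)^{\langle j,\xi_i\rangle}$. Each event $A_j=\{T_j\ge n^{1/2}\}$ has probability $2^{-n}$. None occurs exactly when the $\xi_i$ span the space. Therefore,

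$$
\mathsf P(\text{no }A_j\text{ occurs})=\prod_{k=r+1}^{n}(1-2^{-k})\ \longrightarrow\ \prod_{k>r}(1-2^{-k})<\exp(-2^{-r}).
$$

Thus (1) fails, although $b_n^2\log q\le\log2$.

For permutation tests, let $n_1=n/2$ and $B=\binom n{n_1}$. Fix $\mu<1$ with $\alpha<\mu<-\log(1-\alpha)$. Take as columns the indicators of $q=\lfloor\mu B\rfloor$ distinct subsets of size $n_1$, and put the rows in uniformly random order. The events $\{P_j^+=1/B\}$ are disjoint, each has probability $1/B$, and each leads to a rejection for large $n$. The familywise error rate is then at least $\mu-o(1)$.

Both examples have $\log q\sim n\log2$. We do not determine what happens when $\log q\sim cn$ for a small constant $c$.

## 4. Localization

In this section, we explain how a Gaussian inequality can be applied although the statistics are not approximately Gaussian at the relevant scale.

### 4.1 Intuition

Let $D=\log q$, and reveal all the data except a random fraction $\omega/D$, where $\omega$ is a large constant. Nearly all of the remaining rejection probability then belongs to tests whose conditional rejection probabilities are small, but bounded away from zero. There are only boundedly many such tests. An ordinary central limit theorem therefore applies to them, whatever their dependence.

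After conditioning, the tests are one-sided and have unequal thresholds. We thus need a Gaussian inequality for small half-spaces. It bounds the conditional probability of no rejection below by about $e^{-\Lambda}$, where $\Lambda$ is the sum of the conditional rejection probabilities. Jensen's inequality then removes the conditioning, and the distribution of $\Lambda$ is never needed.

### 4.2 Gaussian half-spaces

For $s>0$, let $\lambda(s)$ be the unique number such that the $N(\lambda(s),1)$ distribution, conditioned on $(-\infty,s]$, has mean zero.

**Proposition 1.** *Let $(Y_1,\ldots,Y_m)$ be a centered Gaussian vector with unit variances, and let $x_j>0$. Then*

$$
\mathsf P(Y_j<x_j\text{ for all }j)\ge\exp\Big\{-\sum_j\int_{x_j}^\infty\lambda(s)\,ds\Big\}.
$$

*Moreover, for every $\zeta>0$, there is $x_\zeta>0$ such that the right side is at least $\exp\{-(1+\zeta)\sum_j\bar\Phi(x_j)\}$ whenever $\min_jx_j\ge x_\zeta$.*

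We do not claim this proposition as new. It follows from Corollary 2 of Courtade (2026), applied to exponentially tilted indicators of half-spaces, a device that Mulgund used for Gaussian maxima (arXiv:2607.14087). We include a short proof in the spirit of the nonsymmetric Šidák inequality of Szarek and Werner (1999).

### 4.3 Sums of random signs

Consider a finite family of sums $S_j=\sum_ib_{ij}e_i$, with $V_j=\sum_ib_{ij}^2$. Let $A_j=\{S_j\ge\tau_j\}$, where $\tau_j$ may depend on the signs in a set $L_j$. Define

$$
E_j=\{S_j\text{ and }V_j\text{ both belong to }[D/K,KD]\}.
$$

**Proposition 2.** *For every $K\ge1$ and $\epsilon\in(0,1)$, there are constants $\eta_0,D_0,B_0>0$ with the following property. If $D\ge D_0$, $\max_{i,j}|b_{ij}|\le\eta_0$ and $\max_j|L_j|\le\eta_0D$, then*

$$
\mathsf P(\text{no }A_j\text{ occurs})\ge\exp\Big\{-\sum_j\mathsf P(A_j)\Big\}-\epsilon-B_0\sum_j\mathsf P(A_j\setminus E_j). \tag{3}
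$$

*The same bound holds if the coefficients, the sets $L_j$ and the functions $\tau_j$ are random and independent of the signs.*

The constants depend neither on the number of signs nor on the number of events. To deduce Theorems 1 and 2, we use the classical symmetrization by pairs. Given the pairs, their sums are fixed, and their differences carry independent random signs.

### 4.4 Comparison to Gaussian approximation

A Gaussian approximation must reproduce the distribution of the maximum, and is therefore sensitive to the joint cumulants of the data. Localization seeks only an inequality, and leaves those cumulants inside $\Lambda$. In return, it does not adapt to positive dependence, as the joint permutation method of Westfall and Young (1993) does. Small random perturbations have been used before to study Gaussian extremes, for instance by Biskup and Louidor (2016). Our proof also uses an exchangeable pair, in the manner of Stein (1986).

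## 5. Partial Coverings

Localization also applies to spherically symmetric data, where it gives a multiplicative bound.

### 5.1 Spherical caps

Suppose that a response $Y\sim N(0,\sigma_Y^2I_d)$ is tested for association with each of $q$ fixed unit vectors $v_j$. The one-sided $t$-test rejects when $Y/\|Y\|$ lies in a cap $\{\theta:\langle\theta,v_j\rangle\ge t\}$, and a two-sided test corresponds to two caps. The probability of no rejection is thus the uncovered proportion of the sphere.

**Theorem 3.** *Consider $q$ caps on $\mathbb S^{d-1}$, each of normalized measure $p$, and let $\mu=qp$. Suppose that $d\to\infty$,*

$$
\log(2+\mu)=o\{\log(1/p)\},\qquad(1+\mu)\log^2(2+\mu)=o(d).
$$

*Then, uniformly over the centers, the uncovered proportion is at least $\{1-o(1)\}\exp[-\{1+o(1)\}\mu]$.*

For fixed $\mu>0$, the assumptions require only $d\to\infty$ and $q\to\infty$. Independent uniform centers leave the proportion $(1-p)^q$ uncovered on average, so the bound is sharp.

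### 5.2 Euclidean balls

For a locally finite family of unit balls in $\mathbb R^d$, let its density be the upper limit, as $R\to\infty$, of the total volume of the balls centered in $[-R,R]^d$ divided by $(2R)^d$. Define its uncovered proportion as the lower limit along the same cubes.

**Theorem 4.** *Suppose that $d\to\infty$ and $(1+\mu)\log^2(2+\mu)=o(d)$. Then every family of unit balls with density at most $\mu$ has uncovered proportion at least $\{1-o(1)\}\exp[-\{1+o(1)\}\mu]$.*

A Poisson arrangement leaves exactly $e^{-\mu}$ uncovered. Hence the largest proportion that can be covered at density one tends to $1-1/e$. The range of $\mu$ is optimal up to a power of $\log d$, because complete coverings of density $O(d\log d)$ exist (Rogers, 1957).

## 6. Supplementary Material

### 6.1 Technical lemmas

**Lemma 2.** *Let $U_j=\sum_ib_{ij}e_i$, $j\le m$, where $\sum_ib_{ij}^2=1$ and $|b_{ij}|\le\beta$. Let $Y$ be centered Gaussian with the same covariance as $U$. Then, for an absolute constant $C$,*

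$$
\sup_x|\mathsf P(U_j<x_j\text{ for all }j)-\mathsf P(Y_j<x_j\text{ for all }j)|\le Cm^{3/2}\beta^{1/4}.
$$

*Proof.* Let $\chi$ be smooth and nonincreasing, equal to one on $(-\infty,0]$ and zero on $[1,\infty)$. The indicator of the orthant lies between $\prod_j\chi\{(u_j-x_j)/h+1\}$ and $\prod_j\chi\{(u_j-x_j)/h\}$. Their Gaussian expectations are within $mh$ of the Gaussian probability. Replacing the signs one at a time by standard normal variables changes either expectation by at most

$$
Ch^{-3}\sum_i\Big(\sum_j|b_{ij}|\Big)^3\le Cm^3\beta/h^3,
$$

by Taylor's formula. Take $h=(m^2\beta)^{1/4}$. ∎

**Lemma 3.** *If $\max_i|b_i|\le1$ and $\sum_ib_i^2\ge V\ge40$, then $\mathsf P(\sum_ib_ie_i\ge V/13)\ge e^{-V/4}$.*

*Proof.* Let $k=\lceil V/20\rceil\le V/2$. Greedily form $k$ disjoint groups of indices, each with sum of squares in $[V/(2k),V/k]$. A sum of signs has fourth moment at most three times its squared variance. By the Paley–Zygmund inequality and symmetry, each group sum is at least half its standard deviation with probability at least $3/32>e^{-2.4}$. The remaining sum is nonnegative with probability at least $1/2$.

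On these independent events, the total is at least $(kV/8)^{1/2}\ge V/13$. Their joint probability is at least $e^{-2.4k}/2\ge e^{-V/4}$. ∎

*Proof of Lemma 1.* Let $D=\log q_0$ and $b=(n/D)^{1/2}\to\infty$. Choose $\zeta\to0$ so slowly that $\zeta b\to\infty$ and $h(\zeta b)/\zeta^3\to0$. Fix a null column, and let $L=\{i:|Y_i|>\zeta b\}$. Then $\mathsf E|L|\le Dh(\zeta b)/\zeta^2$, so $\mathsf P(|L|>\zeta D)\to0$.

Let $\tilde Y_i=Y_iI(i\notin L)$. The averages of $\tilde Y_i$ and $\tilde Y_i^2$ have means $o(1)$ and $1-o(1)$, and variances at most $1/n$ and $\zeta^2/D$. With probability tending to one, the sum of squared deviations outside $L$ is therefore at least $n/2$. After centering and rescaling this sum to $D$, every entry outside $L$ has absolute value at most $2\zeta b(2D/n)^{1/2}\le3\zeta$. All bounds are uniform over the null columns, so (2) holds with $\eta_n=3\zeta$. ∎

### 6.2 Proof of Proposition 1

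The mean of $N(\lambda,1)$ conditioned on $(-\infty,s]$ is $\lambda-\phi(s-\lambda)/\Phi(s-\lambda)$. It increases strictly from $-\infty$ to $s$ as $\lambda$ increases, and it also increases in $s$. Thus $\lambda(s)$ is well defined, positive and decreasing, and

$$
\lambda(s)=\frac{\phi\{s-\lambda(s)\}}{\Phi\{s-\lambda(s)\}}. \tag{4}
$$

Since $\lambda(s)\le\lambda(1)$ for $s\ge1$, equation (4) first gives $s\lambda(s)\to0$, and then $\lambda(s)/\phi(s)\to1$, as $s\to\infty$. This proves the second assertion.

Write $Y_j=\langle g,v_j\rangle$, where $g$ is standard Gaussian and $\|v_j\|=1$. For a compact convex set $\mathcal C$ with the origin in its interior, define

$$
F(\mathcal C)=\min_c\mathsf E\{e^{\langle c,g\rangle}I(g\in\mathcal C)\}\le\mathsf P(g\in\mathcal C).
$$

The minimum is attained, because the expectation tends to infinity with $\|c\|$. Fix a unit vector $v$, and set $\mathcal C_s=\mathcal C\cap\{z:\langle z,v\rangle\le s\}$ and $f(s)=\log F(\mathcal C_s)$. Marginals of log-concave functions are log-concave (Prékopa, 1973). Hence $f$ is an infimum of concave functions, and is finite and concave on $(0,\infty)$.

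Fix $s>0$, and let $c$ be a minimizer for $\mathcal C_s$. For a log-concave function $h$ that is positive near zero,

$$
\mathsf E\{e^{\langle c,g\rangle}I(g\in\mathcal C_{s'})\}=\int_{-\infty}^{s'}h(u)\phi(u)\,du\qquad\text{for all }s'.
$$

By the first-order condition for $c$, the density $w=h\phi/F(\mathcal C_s)$ on $(-\infty,s]$ has mean zero. Let $w_0$ be the density of $N(\lambda(s),1)$ conditioned on the same interval. It also has mean zero, and $w_0(s)=\lambda(s)$ by (4).

We claim that $w(s-)\le w_0(s)$. Otherwise, since $w/w_0$ is log-concave, $\{w>w_0\}$ is an interval with right endpoint $s$. Its left endpoint $a$ is finite, because both densities have mass one. Then $\int(u-a)(w-w_0)\,du>0$, which contradicts the equality of their masses and means.

Either $h$ is continuous at $s$, or it vanishes to the right of $s$. Keeping $c$ fixed thus bounds the right derivative of $f$ at $s$ by $\lambda(s)$. Since $\mathcal C_s=\mathcal C$ for large $s$, integration gives

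$$
F(\mathcal C_x)\ge F(\mathcal C)\exp\Big\{-\int_x^\infty\lambda(s)\,ds\Big\}.
$$

Start from a centered ball of radius $R$, for which $F=\mathsf P(\|g\|\le R)$ by symmetry. Intersect it with the half-spaces one at a time, and let $R\to\infty$. ∎

### 6.3 Proof of Proposition 2

Write $p_j=\mathsf P(A_j)$, $\mu=\sum_jp_j$, $A_j^*=A_j\cap E_j$ and $r_j=\mathsf P(A_j\setminus E_j)$. We may assume $\mu\le\log(1/\epsilon)$, since otherwise (3) is trivial. Set

$$
\zeta=\frac{\epsilon}{1+6\log(1/\epsilon)},\qquad\delta=\frac{\bar\Phi(x_\zeta)}2,\qquad\omega=\frac{4K^3}{\delta\zeta},\qquad\kappa=\frac12\bar\Phi\{(2K)^{3/2}\omega^{1/2}\}.
$$

Take $D_0=\omega$ and $B_0=1+1/\delta$. We choose $\eta_0$ below, in terms of these constants only.

Let $R$ contain each index independently with probability $\pi=\omega/D$. Obtain $e'$ from $e$ by resampling the signs in $R$, and use primes for quantities computed from $e'$. Let $\mathcal F$ be generated by $R$ and the signs outside $R$. Given $\mathcal F$, the vectors $e$ and $e'$ are independent and identically distributed. Define

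$$
M_j=\mathsf P(A_j\mid\mathcal F),\qquad U_j=\sum_{i\in R}b_{ij}e_i,\qquad v_j=\sum_{i\in R}b_{ij}^2 .
$$

In Steps 1–3, we may assume $V_j\in[D/K,KD]$, since otherwise $A_j^*$ is empty.

*Step 1: The resampled block is regular.* Let $G_j=\{R\cap L_j=\emptyset,\ v_j\ge\omega/(2K)\}$. We have $\mathsf Ev_j\ge\omega/K$ and $\mathsf{Var}(v_j)\le\eta_0^2\mathsf Ev_j$. Thus

$$
\mathsf P(G_j^c)\le\eta_0\omega+4K\eta_0^2/\omega\le\zeta
$$

for small $\eta_0$. As $R$ is independent of $e$, we get $\mathsf P(A_j^*\cap G_j^c)\le\zeta p_j$.

*Step 2: The conditional probability is small.* Given $e$, the difference $S_j'-S_j$ has mean $-\pi S_j$ and variance at most $2\pi V_j\le2K\omega$. On $A_j^*$, its mean is at most $-\omega/K$, so $\mathsf P(S_j'\ge S_j\mid e)\le2K^3/\omega$. By exchangeability,

$$
\mathsf E\{I(A_j^*)M_j\}=\mathsf P(A_j^*\cap A_j')\le2\mathsf P(A_j^*,S_j'\ge S_j)+r_j\le\frac{4K^3}{\omega}p_j+r_j .
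$$

Hence $\mathsf P(A_j^*,M_j>\delta)\le\zeta p_j+r_j/\delta$.

*Step 3: The conditional probability is bounded below.* Given $e\in A_j^*$, the variable $U_j$ has mean at most $K\omega$ and variance at most $K\omega$. So it exceeds $2K\omega$ with probability at most $1/(K\omega)\le\zeta$.

On $A_j\cap G_j\cap\{U_j\le2K\omega\}$, resampling leaves $\tau_j$ unchanged, and $U_j'\ge2K\omega$ implies $A_j'$. Let $\beta=\eta_0(2K/\omega)^{1/2}$. On this event, Lemma 2 gives $M_j\ge2\kappa-C\beta^{1/4}\ge\kappa$ for small $\eta_0$. Therefore $\mathsf P(A_j^*\cap G_j,M_j<\kappa)\le\zeta p_j$.

*Step 4: Gaussian comparison.* The set

$$
\mathcal J=\{j:G_j\text{ holds and }\kappa\le M_j\le\delta\}
$$

is $\mathcal F$-measurable. By Steps 1–3,

$$
\sum_j\mathsf P(A_j,\ j\notin\mathcal J)\le3\zeta\mu+B_0\sum_jr_j. \tag{5}
$$

Let $\Lambda=\sum_jM_j$, and suppose first that $\Lambda\le1/\zeta$. Then $|\mathcal J|\le1/(\zeta\kappa)$. Given $\mathcal F$, each $A_j$ with $j\in\mathcal J$ has the form $\{U_j/v_j^{1/2}\ge x_j\}$. Choose $\eta_0$ so small that

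$$
C\beta^{1/4}\le\zeta\kappa,\qquad C(\zeta\kappa)^{-3/2}\beta^{1/4}\le\zeta .
$$

Lemma 2 gives $\bar\Phi(x_j)\le(1+\zeta)M_j\le2\delta$, so $x_j\ge x_\zeta$. Lemma 2 and Proposition 1 now yield

$$
\mathsf P(\text{no }A_j\text{ with }j\in\mathcal J\text{ occurs}\mid\mathcal F)\ge\exp\{-(1+\zeta)^2\Lambda\}-\zeta .
$$

This also holds when $\Lambda>1/\zeta$, since the right side is then negative. Take expectations, and use $\mathsf E\Lambda=\mu$, Jensen's inequality and (5). Since $(1+\zeta)^2\le1+3\zeta$, we obtain

$$
\mathsf P(\text{no }A_j\text{ occurs})\ge e^{-\mu}-\zeta-6\zeta\mu-B_0\sum_jr_j .
$$

This proves (3). For random coefficients, apply (3) conditionally, and use Jensen's inequality once more. ∎

### 6.4 Proof of Theorem 1

Split each two-sided event into two one-sided events, and change signs where needed. This leaves at most $2q$ upper tail events, with the same total probability. Let $D=\log q$ and $\eta=b_nD^{1/2}\to0$. Multiply the summands and thresholds by $D^{1/2}$, so that $|X_{ij}|\le\eta$ and $\mathsf{Var}(T_j)=D$.

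Take two independent copies $X^+$ and $X^-$ of the array. For each $i$, let the sign $e_i$ assign one of $X_i^+,X_i^-$ to $X_i$, and the other to $\tilde X_i$. Then $X$ and $\tilde X$ are independent copies of the array. Put

$$
b_{ij}=\frac{X_{ij}^+-X_{ij}^-}2,\qquad W_j=\sum_i\frac{X_{ij}^++X_{ij}^-}2 .
$$

We have $T_j=W_j+S_j$ and $S_j=(T_j-\tilde T_j)/2$. This is the setting of Proposition 2, with $L_j$ empty. It remains to show that $\sum_j\mathsf P(A_j\setminus E_j)\to0$ for a fixed $K$. We drop the index $j$.

First, we bound the threshold below. We have $\mathsf EV=D/2$, $\mathsf{Var}(V)\le\eta^2D/2$, $\mathsf EW=0$ and $\mathsf{Var}(W)=D/2$. Let $c=1/104$. For large $D$, both $V\ge D/4$ and $W\ge-cD$ hold with probability at least $1/2$. Lemma 3 then gives

$$
\mathsf P(T\ge cD)\ge\tfrac12e^{-D/16}>c_0/q .
$$

Thus $T\ge cD$ on $A$.

Next, condition on $X$, and suppose $A$ occurs. Chebyshev's inequality gives

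$$
\mathsf P(S<cD/4\mid X)\le\mathsf P(\tilde T>cD/2)\le4/(c^2D).
$$

Moreover, $\mathsf E(V\mid X)=(\sum_iX_i^2+D)/4\ge D/4$ and $\mathsf{Var}(V\mid X)\le\eta^2\mathsf E(V\mid X)$. Hence $\mathsf P(V<D/8\mid X)\le16\eta^2/D$.

Finally, $e^x\le1+2x$ on $[0,1]$ gives $\mathsf Ee^V\le e^D$, so $\mathsf P(V>4D)\le e^{-3D}$. Hoeffding's bound for signs gives $\mathsf P(S>4D,V\le4D)\le e^{-2D}$. With $K=4/c$, we conclude that

$$
\sum_j\mathsf P(A_j\setminus E_j)\le O(c_0/D)+4qe^{-2D}\to0 .
$$

Apply Proposition 2, and let $\epsilon\to0$. ∎

### 6.5 Proof of Theorem 2

Let $D=\log q_0$, $\mu_\alpha=-\log(1-\alpha)$ and $\eta=\eta_n$. The first true null to be rejected has rank at most $q-q_0+1$. Any false rejection thus requires

$$
\min_{j\in\mathcal H_0}P_j\le u:=1-(1-\alpha)^{1/q_0}\le\mu_\alpha e^{-D}.
$$

By exchangeability, we may condition on the null columns and take the first group $G$ to be a uniform subset of size $n_1$. Each event $\{P_j\le u\}$ is then a union of at most two one-sided events, whose probabilities sum to at most $u$. By (2), the irregular columns contribute $o(1)$ to the unconditional error rate, and we discard them.

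Fix one of the remaining events $A$, and change signs so that it is an upper tail event. Normalize its scores as in the definition of regularity. Let $a_i^\circ=a_iI(i\notin L)$ and $T^\circ(G)=\sum_{i\in G}a_i^\circ$. Then $A=\{T^\circ(G)\ge\tau(G\cap L)\}$ for some function $\tau$. All bounds below are uniform over these events.

*Step 1: For large $n$, $T^\circ(G)\ge cD$ on $A$, where $c=\gamma/208$.* Suppose some $G_0\in A$ has $T^\circ(G_0)<cD$. Then

$$
A\supseteq\{G\cap L=G_0\cap L,\ T^\circ(G)\ge cD\}.
$$

Regularity gives $D\le n\eta^2$, so $|L|\le\eta^3n\le\gamma n/2$. Revealing the elements of $L$ one at a time shows that

$$
\mathsf P(G\cap L=G_0\cap L)\ge(\gamma/2)^{\eta D}\ge e^{-D/4}.
$$

Given this event, $G\setminus L$ is a uniform subset of some size $k$ among $n'=n-|L|$ indices, and $m=\min(k,n'-k)\ge\gamma n/2$. Generate it by drawing $m$ disjoint random pairs and $k-m$ further members, and choosing one element of each pair by a random sign. Then $T^\circ=W+\sum_lb_le_l$, where the $b_l$ are the half differences within pairs, and $W$ does not depend on the signs.

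Here $\mathsf EW=0$ and $\mathsf{Var}(W)\le\mathsf{Var}(T^\circ)\le D$. The sum $V=\sum_lb_l^2$ satisfies

$$
V\le D/2,\qquad\mathsf EV=\frac{mD}{2(n'-1)}\ge\frac{\gamma D}4 .
$$

Thus $\mathsf P(V\ge\gamma D/8)\ge\gamma/4$. For large $D$, this event and $W\ge-cD$ hold together with probability at least $\gamma/8$. By Lemma 3,

$$
\mathsf P(A)\ge e^{-D/4}(\gamma/8)e^{-\gamma D/32}>u,
$$

which is a contradiction.

*Step 2: Reduction to random signs.* We now use one pairing for all columns. Draw $n_1$ disjoint random pairs from $\{1,\ldots,n\}$. Let a random sign assign one member of each pair to $G$, and the other to $\tilde G$. Let $b_l$ be the half difference of $a^\circ$ in pair $l$, so that

$$
|b_l|\le\eta,\qquad S=\sum_lb_le_l=\frac{T^\circ(G)-T^\circ(\tilde G)}2,\qquad V\le D/2 .
$$

Given the pairs, $G\cap L$ depends on at most $\eta D$ signs. Hence the events have the form required by Proposition 2.

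Condition on $G\in A$. The partners of its members are given by a uniform injection into $G^c$. So $T^\circ(\tilde G)$ has mean $-(n_1/n_2)T^\circ(G)\le0$ and variance at most $D$. By Step 1,

$$
\mathsf P(S<cD/4\mid G)\le4/(c^2D).
$$

Put $c_{gh}=(a_g^\circ-a_h^\circ)^2/4\le\eta^2$ for $g\in G$ and $h\notin G$. Since the $a_i^\circ$ sum to zero,

$$
\mathsf E(V\mid G)=\frac1{n_2}\sum_{g,h}c_{gh}\ge\frac{n_1D}{4n_2}\ge\frac{\gamma D}4 .
$$

For a uniform permutation $\sigma$ of $N$ objects, the variance of $\sum_ic_{i\sigma(i)}$ is at most $(N-1)^{-1}\sum_{i,k}c_{ik}^2$ (Hoeffding, 1951). Padding our array with zero rows, we get $\mathsf{Var}(V\mid G)\le2\eta^2\mathsf E(V\mid G)$. Therefore

$$
\mathsf P(V<\gamma D/8\mid G)\le32\eta^2/(\gamma D).
$$

Finally, $V\le D/2$ implies $\mathsf P(S>2D)\le e^{-4D}$.

With $K=4/c$, the sum of $\mathsf P(A\setminus E)$ over the at most $2q_0$ events is $O(1/D)$. Their total probability is at most $\mu_\alpha$. By Proposition 2, none of them occurs with probability at least $e^{-\mu_\alpha}-o(1)=1-\alpha-o(1)$. ∎

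### 6.6 Proof of Theorem 3

Write the caps as $\{\theta:\langle\theta,v_j\rangle\ge t\}$. Since $p\to0$, we may assume $0<t<1$. Let $k=d-1$ and $\ell=\log(2+\mu)$. Choose $w\to\infty$ so slowly that $w\ell=o\{\log(1/p)\}$ and $w^3(1+\mu)\ell^2=o(d)$, and set

$$
\omega=w\ell,\qquad\beta^2=4w(1+\mu)/k,\qquad r^2=k(1-\beta).
$$

Then $\omega\to\infty$, while $\omega\beta\to0$, $\omega/k^{1/2}\to0$ and $\mu e^{-\omega/6}\to0$. For a standard Gaussian vector $g$ of dimension $k$, we have

$$
\mathsf P(\|g\|<r)\le e^{-k\beta^2/4}=e^{-w(1+\mu)},\qquad\mathsf E\exp\{\omega(\|g\|^2-r^2)_+/k\}\to1. \tag{6}
$$

The first bound is the chi-square lower tail inequality of Laurent and Massart (2000). For the second, the exponent tends to zero in probability, and the chi-square moment generating function shows that the exponentials are bounded in $L^2$.

*Step 1: Estimates for a single cap.* A coordinate of a uniform point has the log-concave density $f(s)\propto(1-s^2)^{(d-3)/2}$. Let $Q$ be its survival function, and $\nu=f(t)/p$. Log-concavity of $Q$ gives

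$$
Q(t+h)\le pe^{-\nu h}\qquad\text{for all real }h. \tag{7}
$$

Taking $h=-t$ shows that $\nu t\ge\log\{1/(2p)\}\ge\omega\ge1$ for large $d$. Direct integration and (7) then give

$$
\frac{\nu(1-t^2)}k=\frac1p\int_t^1sf(s)\,ds\le t+\frac1\nu\le2t. \tag{8}
$$

*Step 2: Localization.* Let $\theta$ be uniform on the sphere, and let $g$ be standard Gaussian in $\theta^\perp$. Define

$$
\sigma^2=\frac{2\omega}{\nu tk},\qquad\theta'=\frac{\theta+\sigma g}{(1+\sigma^2\|g\|^2)^{1/2}},\qquad t_*=t(1+\sigma^2r^2)^{1/2}.
$$

By rotation invariance, $\theta'$ is uniform and independent of $\|g\|$. Let $s_j=\langle\theta,v_j\rangle$, and consider the half-spaces

$$
H_j=\{g:s_j+\sigma\langle g,v_j\rangle\ge t_*\}.
$$

If $\|g\|\ge r$ and $g$ belongs to no $H_j$, then $\theta'$ is uncovered. Given $\theta$, the Gaussian measure of $H_j$ is

$$
M_j=\bar\Phi(x_j),\qquad x_j=\frac{t_*-s_j}{\sigma(1-s_j^2)^{1/2}} .
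$$

We have $\mathsf EM_j=\mathsf EQ(t\rho)$, where $\rho^2=(1+\sigma^2r^2)/(1+\sigma^2\|g\|^2)$. Moreover,

$$
1-\rho\le\log(1/\rho)\le\sigma^2(\|g\|^2-r^2)_+/2 .
$$

By (6) and (7), the sum $\Lambda=\sum_jM_j$ satisfies $\mathsf E\Lambda\le\{1+o(1)\}\mu$.

*Step 3: The half-spaces are small.* Let $\mathcal E$ be the event that $s_j\le t+\omega/(6\nu)$ for all $j$. By (7), $\mathsf P(\mathcal E^c)\le\mu e^{-\omega/6}\to0$.

Since $\omega/(\nu t)\le\sigma^2r^2\le2$, we have $t_*-t\ge t\sigma^2r^2/3\ge\omega/(3\nu)$. Put $y_j=\nu(t-s_j)_+$. On $\mathcal E$, it follows that $t_*-s_j\ge(\omega/6+y_j)/\nu$. From (8) and $1-s_j^2\le1-t^2+2t(t-s_j)_+$, we also have

$$
\sigma^2(1-s_j^2)\le\frac{4\omega}{\nu^2}\Big(1+\frac{y_j}k\Big).
$$

As $\omega/6\le k$ for large $d$, we conclude that, on $\mathcal E$, each $x_j$ is positive and

$$
x_j^2\ge\frac{(\omega/6+y_j)^2}{4\omega(1+y_j/k)}\ge\frac\omega{144}\to\infty .
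$$

*Step 4: Conclusion.* Apply Proposition 1 given $\theta\in\mathcal E$, and then Jensen's inequality conditionally on $\mathcal E$. The uncovered proportion is at least

$$
\mathsf P(\mathcal E)\exp\Big[-\{1+o(1)\}\frac{\mathsf E\Lambda}{\mathsf P(\mathcal E)}\Big]-e^{-w(1+\mu)}. \tag{9}
$$

The last term is $o(e^{-2\mu})$, which completes the proof. ∎

### 6.7 Proof of Theorem 4

It suffices to treat periodic families. Indeed, keep the centers in $[-R,R]^d$, and repeat them periodically. For large $R$, the resulting density is at most $\mu+1/d$. A point of $[-R+1,R-1]^d$ that is uncovered by the periodic family is also uncovered by the original one, and the boundary layer is negligible as $R\to\infty$.

Choose $w,\omega,\beta,r$ as in Section 6.6, now with $k=d$ and without the condition involving $p$. Let $x$ be uniform on a period cell, let $g$ be an independent standard Gaussian vector, and put $\sigma^2=2\omega/d^2$. Then $x+\sigma g$ is uniform modulo the period lattice. For every center $z$, define the half-space

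$$
H_z=\{g:\|x-z\|^2+2\sigma\langle g,x-z\rangle+\sigma^2r^2\le1\}.
$$

Its defining inequality is equivalent to

$$
\|x+\sigma g-z\|^2\le1+\sigma^2(\|g\|^2-r^2).
$$

Thus $x+\sigma g$ is uncovered if $\|g\|\ge r$ and $g$ belongs to no $H_z$. Let $\Lambda$ be the sum of the Gaussian measures of these half-spaces given $x$. Integrating first over $x$ and using (6), we obtain

$$
\mathsf E\Lambda\le\mu\,\mathsf E\{1+\sigma^2(\|g\|^2-r^2)\}_+^{d/2}\le\{1+o(1)\}\mu .
$$

For large $d$, we have $\omega/d\le\sigma^2r^2\le1$. Let $\mathcal E$ be the event that $\|x-z\|^2\ge1-\sigma^2r^2/2$ for all centers $z$. Then

$$
\mathsf P(\mathcal E^c)\le\mu\{1-\omega/(2d)\}^{d/2}\le\mu e^{-\omega/4}\to0 .
$$

With $s=\|x-z\|$, the measure of $H_z$ is $\bar\Phi\{(s^2-1+\sigma^2r^2)/(2\sigma s)\}$. The argument of $\bar\Phi$ increases with $s$. On $\mathcal E$, it is therefore at least $\sigma r^2/4\ge(2\omega)^{1/2}/8\to\infty$.

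Proposition 1 extends to countably many half-spaces by a monotone limit. The bound (9) follows as before, and proves the theorem. ∎
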